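\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Blow-up of the skin friction for the 3D Prandtl equations]{Finite-time blow-up of the skin friction for the three-dimensional Prandtl equations}
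\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth solution of the two-dimensional Prandtl equations, the vorticity is bounded in terms of the initial datum and the pressure. We prove that in three dimensions it can become infinite in finite time. Starting from the monotone Rayleigh layer, we construct an outer flow, smooth up to the singular time and arbitrarily close to a uniform stream, under which the skin friction at one point of the wall tends to infinity. The velocity stays uniformly close to the Rayleigh layer, so the singularity is not a separation. The proof uses a local form of the equations and an infinite sequence of oblique waves near the wall, each of which stretches the vorticity by a definite factor.
\end{abstract}

\subjclass[2020]{35Q35, 35B44, 76D10}
\keywords{3D Prandtl boundary layer, blow-up, skin friction, vortex stretching, secondary flow}
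\maketitle

\section{Introduction and main results}

Prandtl's equations describe a slightly viscous incompressible flow in the thin layer where it adjusts to the no-slip condition. The normal derivative of the tangential velocity is the leading part of the vorticity, and its value on the wall is the skin friction. The boundary layer approximation of the Navier--Stokes equations presupposes that this quantity stays finite.

In two dimensions it does, by a maximum principle which holds for every smooth solution (Remark \ref{rem2d}). Control of the vorticity underlies the local theory for monotone data \cite{OS,AWXY,MW} and the global theory under favorable pressure \cite{XZ,JLY}. Without monotonicity the problem is ill-posed in Sobolev spaces \cite{GD,GN}, and well-posed for analytic data \cite{SC} and in Gevrey classes \cite{GM,DG}. Singularities do occur \cite{VS,EE,KVW,CGIM}, but they concern the tangential gradient and the thickness of the layer.

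In three dimensions the direction of the velocity may vary across the layer, and the vorticity equation has a stretching term. Liu, Wang and Yang solved the problem when there is no such secondary flow \cite{LWY1}. They also showed that secondary flow causes linear ill-posedness and nonlinear instability, even for monotone components \cite{LWY2}. Li and Yang \cite{LY} obtained local well-posedness up to Gevrey index $2$ when one component has non-degenerate critical points, and they singled out a theory in finite regularity as an open problem. Their structural assumption was removed in \cite{LMY}. These works do not decide whether stretching can make the vorticity large. In the formal description of three-dimensional separation \cite{VC} it does not: the solution is assumed to remain regular in Lagrangian variables.

This paper shows that stretching does produce singularities, and that they occur on the wall. For $x\in\R^2$ and $z>0$, let $\mathbf u=(\mathbf u_1,\mathbf u_2)$ and $w$ be the tangential and normal velocities. The system is
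\begin{equation}\label{prandtl}
\left\{\begin{aligned}
&\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+w\partial_z\mathbf u-\partial_z^2\mathbf u+\nabla p=0,\qquad \dv\mathbf u+\partial_zw=0,\\
&(\mathbf u,w)|_{z=0}=0,\qquad \lim_{z\to\infty}\mathbf u=U(t,x).
\end{aligned}\right.
\end{equation}
Here $\nabla$ and $\dv$ act in $x$, and the outer flow obeys Bernoulli's law
\begin{equation}\label{bern}
\partial_tU+U\cdot\nabla U+\nabla p=0.
\end{equation}
For the uniform stream $U=(0,1)$, a monotone solution is the Rayleigh layer
\[
\mathbf u^R(t,z)=\Big(0,\ \erf\frac{z}{2\sqrt{1+t}}\Big).
\]

\begin{theorem}\label{main}
Let $T>0$, $\eps_0>0$ and $n_0\in\mathbb N$. There is a solution $(U,p)$ of \eqref{bern} on $[0,T]\times\R^2$, with $U$, $\nabla p$ and all their derivatives bounded, such that
\[
\norm{U-(0,1)}_{C^{n_0}([0,T]\times\R^2)}+\norm{\nabla p}_{C^{n_0}([0,T]\times\R^2)}\le\eps_0,
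\]
and there is a solution $(\mathbf u,w)$ of \eqref{prandtl} on $[0,T)$ with the following properties.

\noindent (i) The solution is $C^\infty$, and $\mathbf u=\mathbf u^R$ near $t=0$. For every $T'<T$, all derivatives of $\mathbf u-U$ decay exponentially in $z$, uniformly on $[0,T']\times\R^2$.

\noindent (ii) $|\mathbf u-\mathbf u^R|\le\eps_0$ for all $t<T$, $x\in\R^2$ and $z\ge0$.

\noindent (iii) The skin friction at the origin blows up:
\[
\lim_{t\to T}\big|\partial_z\mathbf u(t,0,0)\big|=+\infty.
\]
\end{theorem}

To our knowledge, this is the first solution of the Prandtl equations whose vorticity blows up in finite time. In particular, in three dimensions not even $\partial_z\mathbf u$ can be estimated a priori by finitely many derivatives of the data. This is so on arbitrarily short time intervals and arbitrarily near a monotone shear flow.

\begin{remark}\label{rem2d}
Nothing of this kind happens in two dimensions. For scalar $x$ and $\mathbf u$, put $L=\partial_t+\mathbf u\partial_x+w\partial_z-\partial_z^2$ and $\Phi=(\partial_z\mathbf u)^2-2p_x\mathbf u$. Then $\partial_z\Phi=0$ on the wall, and
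\[
L\mathbf u=-p_x,\qquad L\Phi\le2p_x^2-2\mathbf u(p_{tx}+\mathbf up_{xx}).
\]
So for solutions as in (i), the maximum principle bounds $|\mathbf u|+|\partial_z\mathbf u|$ in terms of its initial supremum, $T$ and $\norm{p_x}_{C^1}$.
\end{remark}

\begin{remark}
The Rayleigh layer plays no special role. Theorem \ref{general} produces the same singularity near every tangentially analytic solution, in the sense of Definition \ref{defreg}, whose secondary flow satisfies an open condition on one normal line.
\end{remark}

\begin{remark}
There is no body force, but the outer flow is part of the construction. For $t<T$ the pressure is analytic in $x$, and so is the solution in the coordinates of Subsection \ref{subnot}. Up to $t=T$ we obtain only $C^\infty$ bounds on the outer flow. We do not know whether the vorticity can blow up when the outer flow is constant, or Gevrey of index at most $2$ up to time $T$.
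\end{remark}

The paper is organized as follows. Section \ref{sec2} reformulates the system, explains the method and states the key amplification result. Sections \ref{sec3} and \ref{sec4} contain the linear estimates. The amplification result is proved in Section \ref{sec5}, and Theorem \ref{main} in Section \ref{sec6}.

\section{Notations and methodology}\label{sec2}

\subsection{Notations}\label{subnot}
As normal coordinate we use a scalar $y$ which is transported and diffused by the flow, and we put $J=\partial_zy$. In the variables $(t,x,y)$, with $y>0$, this leads to the local system
\begin{equation}\label{local}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u-J^2\partial_y^2u=-\nabla p,\\
&\partial_tJ+u\cdot\nabla J-J^2\partial_y^2J=J\dv u,\\
&u|_{y=0}=0,\qquad\partial_yJ|_{y=0}=0.
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{conv}
Let $(u,J,p)$ be a smooth solution of \eqref{local} with $J$ and $J^{-1}$ positive and bounded. Put $Z=\int_0^yJ^{-1}dy'$ and
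\[
\mathbf u(t,x,Z)=u,\qquad w(t,x,Z)=\partial_tZ+u\cdot\nabla Z+\partial_yJ.
\]
Then $(\mathbf u,w)$ satisfies the equations and the wall conditions in \eqref{prandtl}, and $\partial_z\mathbf u=J\partial_yu$.
\end{lemma}

\begin{proof}
Since $\partial_z=J\partial_y$, the operator $\partial_t+\mathbf u\cdot\nabla+w\partial_z-\partial_z^2$ becomes $\partial_t+u\cdot\nabla-J^2\partial_y^2$. Moreover,
\[
\dv\mathbf u=\dv u-J\partial_yu\cdot\nabla Z,\qquad
\partial_zw=-J^{-1}(\partial_tJ+u\cdot\nabla J)+J\partial_yu\cdot\nabla Z+J\partial_y^2J.
\]
These add up to zero by the equation for $J$. Finally $w=\partial_yJ=0$ on the wall.
\end{proof}

If $c(x)=\int e^{ix\cdot\xi}\,\hat c(d\xi)$ for a measure $\hat c$, we write $|c|_R=\int e^{R|\xi|}|\hat c|(d\xi)$. This is an algebra norm.

\begin{definition}\label{defreg}
A smooth solution of \eqref{local} on $[0,T]$ is \emph{regular} if $\inf J>0$ and, for all $i,k\ge0$, there is $R>0$ with $\sup_{t,y}|\partial_t^i\partial_y^k(u,J,\nabla p)|_R<\infty$. Its skin friction at the origin is $\tau(t)=J|\partial_yu|(t,0,0)$.
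\end{definition}

In the next condition, $\gamma>0$ is the absolute constant fixed in \eqref{gamma}.

\begin{assumption}\label{ass}
We have $\partial_yu(T,0,0)\ne0$. Moreover, there are a unit vector $e$ orthogonal to it and $y_*>0$ such that the cross-flow profile $\phi(y)=e\cdot u(T,0,y)$ satisfies
\begin{gather*}
\phi''(0)>0,\qquad\phi'>0\ \text{ on }(0,y_*+1],\qquad\inf_{y\ge y_*}\phi>0,\\
\sup_{y\ge y_*}J^2|\phi''|<\frac{\gamma^2}4\,(J^2\phi'')(0),\qquad\text{where }J=J(T,0,y).
\end{gather*}
\end{assumption}

The equation on the wall gives $(J^2\phi'')(0)=e\cdot\nabla p(T,0)$. So the first inequality says that the pressure gradient is not parallel to the skin friction.

\subsection{Difficulties and methodologies}
Take $e$ as the $x_1$-direction. Near the wall, on the scales
\[
y\sim\delta,\qquad T-t\sim\delta^2,\qquad x_2\sim\delta^3,\qquad x_1\sim\delta^4,
\]
the flow looks like $u=(y^2/2,y)$, $J=1$. The linearization at this flow has a growing oblique mode, whose $J$-component does not vanish on the wall. We launch it by a pressure pulse of size $\delta^N$. After a time of order $\delta^2\log(1/\delta)$ it reaches a small fixed amplitude $\eps$, and the skin friction has been multiplied by about $1+\eps$. We then repeat this with a much smaller $\delta$, in the new cross-flow direction.

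There are two difficulties. First, $\eps$ must not depend on the preceding steps, although the solution they leave behind is increasingly singular. We therefore separate the constants that come from the model flow from those that come from the given solution. The latter always appear multiplied by a positive power of $\delta$. Second, the pressure acts on the whole normal line. The usual analytic estimates allow its effect away from the wall to grow much faster than the mode. A commutator estimate in the sheared region, of the kind familiar from hypoelliptic equations, excludes this.

Several ideas come from earlier work. Blow-up through successively amplified layers with a flat forcing follows the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see \cite{ABC} for its development for the Euler equations. The neutral mode of the profile $y^2/2$ underlies the asymptotic theory of marginal separation \cite{SSK}, where short-wave instability is also known \cite{RS}. It is a relative, at the wall, of the instability in \cite{CHT,GD}. The coordinate $y$ is a variant of Crocco's, and can be seen as a nonlinear version of the auxiliary functions in \cite{DG,LMY}. The facts that we need about the mode are proved below.

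\subsection{Amplification of the skin friction}
Sections \ref{sec3}--\ref{sec5} are devoted to the following result. Its essential point is that $c_n$ does not depend on the solution.

\begin{proposition}\label{step}
For every $n\in\mathbb N$ there is $c_n>0$ with the following property. Let $(u,J,p)$ be a regular solution on $[0,T]$ satisfying Assumption \ref{ass}, and let $\eps_1\in(0,T)$. Then there are $T_1\in(T-\eps_1,T)$ and a regular solution $(\tilde u,\tilde J,\tilde p)$ on $[0,T]$, satisfying Assumption \ref{ass} and equal to $(u,J,p)$ for $t\le T_1$, such that
\begin{gather}
\norm{\tilde p-p}_{C^{n+1}}+\sup|\tilde u-u|+\sup\frac{|\tilde Z-Z|}{1+y}\le\eps_1,\label{stepa}\\
\tilde\tau(T)\ge(1+c_n)\tau(T),\qquad\tilde\tau(t)\ge\tfrac12\tau(T)\quad\text{for }T_1\le t\le T.\label{stepb}
\end{gather}
\end{proposition}

\section{Estimates on the model operator}\label{sec3}

We write perturbations of $(u,J)$ as $f=(f_1,f_2,f_3)$, with $f'=(f_1,f_2)$. The boundary conditions are always
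\begin{equation}\label{bc}
f'|_{y=0}=0,\qquad\partial_yf_3|_{y=0}=0.
\end{equation}
The linearization of \eqref{local} at $u=(y^2/2,y)$, $J=1$ is
\[
\cL_0f=\big(\partial_t+\tfrac12y^2\partial_1+y\partial_2-\partial_y^2\big)f-(2f_3,\,0,\,\dv f').
\]
In Fourier variables $\cL_0=\partial_t-A(\xi)$, where
\[
A(\xi)f=\partial_y^2f-iVf+(2f_3,\,0,\,i\xi\cdot f'),\qquad V=\tfrac12\xi_1y^2+\xi_2y.
\]
We realize $A(\xi)$ in $L^2(\R_+)^3$ through its quadratic form. It is a bounded perturbation of a maximal dissipative operator, and it has compact resolvent if $\xi_1\neq0$. The operator $A(-\xi)$ is its complex conjugate.

The subspace $\{f_2=0\}$ is invariant, and it contains every eigenfunction with $\re\lambda\ge0$. On this subspace $A(\xi)$ is symmetric for the bilinear form
\[
\langle f,g\rangle=\int_0^\infty\Big(f_3g_3+\frac{i\xi_1}2f_1g_1\Big)dy.
\]
For $\xi_1>0$, scaling in $y$ shows that it is similar there to $\xi_1^{1/2}A(1,\xi_2\xi_1^{-3/4})$.

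\begin{lemma}\label{compact}
Let $\xi^n\to\xi$ with $\xi_1\ne0$, and let $\re\lambda_n\ge0$. Suppose that $\norm{f_n}_{L^2}=1$ and $(\lambda_n-A(\xi^n))f_n\to0$ in $L^2$. Then a subsequence of $\lambda_n$ converges to an eigenvalue of $A(\xi)$.
\end{lemma}

\begin{proof}
Testing with $f_n$ gives $\re\lambda_n+\norm{\partial_yf_n}_{L^2}^2\le C$, hence $\norm{f_n}_{L^\infty}\le C$. Put $W_n=V(\xi^n,\cdot)+\im\lambda_n$, and let $d_n$ be the distance to the real zeros of this quadratic polynomial. Test with $\operatorname{sgn}(W_n)\min(1,d_n/h)f_n$ and take the imaginary part:
\[
\int|W_n|\min(1,d_n/h)|f_n|^2dy\le C(1+h^{-1}).
\]
Consequently, for all $h,L>0$,
\[
1\le C\big(h+|\{y\ge0:|W_n|\le L\}|\big)+C(1+h^{-1})L^{-1}.
\]
If $|\im\lambda_n|\to\infty$, the measure on the right tends to zero. Choosing $h$ small and then $L$ large gives a contradiction. Thus $\lambda_n$ is bounded, and the first inequality bounds $\norm{yf_n}_{L^2}$. A subsequence of $f_n$ then converges in $L^2$, and its limit is an eigenfunction.
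\end{proof}

\begin{lemma}\label{mode}
Let $\alpha=1+i$. There are $k_0,c_0>0$ and an analytic function
\[
\lambda_0(k)=-c_0\alpha^{3/2}k+O(k^2)
\]
such that, for real $|k|\le k_0$, $\lambda_0(k)$ is an algebraically simple eigenvalue of $A(1,k)$, and no other eigenvalue has $\re\lambda\ge0$. The eigenfunction $\varphi=(\varphi_1,0,\varphi_3)$ is smooth in $k$ with values in the Schwartz class, and
\begin{equation}\label{nondeg}
\varphi_3(0)=1,\qquad\langle\varphi,\varphi\rangle\ne0,\qquad\int_0^\infty\varphi_1\,dy\ne0.
\end{equation}
For every real $k$, all eigenvalues of $A(1,k)$ satisfy $\re\lambda\le1$.
\end{lemma}

\begin{proof}
Let $f_2=0$ and $G_\pm=f_3\pm\alpha f_1/2$. Since $\alpha^2=2i$, the eigenvalue problem reads
\[
(\lambda+iV-\partial_y^2)G_\pm=\pm\alpha G_\pm,\qquad G_+(0)=G_-(0),\quad G_+'(0)+G_-'(0)=0.
\]
Testing with $G_\pm$ and adding gives $\re\lambda\le\re\alpha=1$.

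Let $D_\nu$ be the parabolic cylinder function, that is, the decaying solution of $-D''+\frac14\zeta^2D=(\nu+\frac12)D$. We use the classical identities \cite[Chapter 16]{WW}
\[
D_\nu(0)=\frac{2^{\nu/2}\sqrt\pi}{\Gamma(\frac{1-\nu}2)},\qquad D_\nu'(0)=-D_{\nu+1}(0)=\nu D_{\nu-1}(0).
\]
The $L^2$ solutions $G_\pm$ are the multiples of $D_{\nu\pm1}(\alpha^{1/2}(y+k))$, where
\[
\nu=-\tfrac12-\alpha^{-1}\big(\lambda-\tfrac i2k^2\big).
\]
So $\lambda$ is an eigenvalue if and only if $\Delta(\nu,\alpha^{1/2}k)=0$, with $\Delta(\nu,\zeta)=\partial_\zeta(D_{\nu+1}D_{\nu-1})$. The identities give
\[
\Delta(\nu,0)=(2\nu+1)D_\nu(0)D_{\nu-1}(0),\qquad\partial_\zeta\Delta(-\tfrac12,0)=-D_{-1/2}(0)^2.
\]
For $k=0$ the eigenvalues are therefore $0$ and $-\alpha(\nu+\frac12)$, $\nu=1,2,\dots$. The zero at $\lambda=0$ is simple. The implicit function theorem gives $\lambda_0(k)$, with $c_0=D_{-1/2}(0)/(2D_{-3/2}(0))>0$. By Lemma \ref{compact}, eigenvalues with $\re\lambda\ge0$ tend to $0$ as $k\to0$. For small $k$ they must then equal $\lambda_0(k)$.

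Normalize $G_\pm(0)=1$, so that $\varphi_3(0)=1$. By continuity, it suffices to check the rest of \eqref{nondeg} for $k=0$. Then
\[
\langle\varphi,\varphi\rangle=\frac12\int(G_+^2+G_-^2)\,dy,\qquad\int\varphi_1\,dy=\frac1\alpha\int(G_+-G_-)\,dy.
\]
In both integrals we may rotate the contour so that $\zeta=\alpha^{1/2}y$ is real. For $\zeta\ge0$, the functions $D_{1/2}$ and $D_{-3/2}$ are positive, because the Dirichlet operator $-\partial_\zeta^2+\zeta^2/4$ on the half-line is at least $3/2$. The Wronskian $G_-\partial_\zeta G_+-G_+\partial_\zeta G_-$ has derivative $-2G_+G_-<0$ and vanishes at infinity, so it is positive. Hence $G_+>G_->0$ for $\zeta>0$, which proves \eqref{nondeg}. Finally, a Jordan chain would force $\langle\varphi,\varphi\rangle=0$.
\end{proof}

Since $\re\alpha^{3/2}>0$, the function $\Sigma(k)=\re\lambda_0(-k)$ has a positive derivative at $0$. Decrease $k_0$ so that, on $(0,k_0]$, $\Sigma$ increases and $k^{-3/2}\Sigma(k)$ decreases. Fix once and for all $0<K\le\min(k_0/2,1/4)$ so small that
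\begin{equation}\label{gamma}
\gamma:=\Sigma(K)\ge(K/k_0)^{3/2},\qquad\text{and put }\ \xi_*=(1,-K).
\end{equation}
By scaling and Lemma \ref{mode}, the eigenvalues of $A(s\xi_*)$ satisfy
\begin{equation}\label{line}
\re\lambda\le\gamma\max(1,|s|^{7/8}),\qquad s\ne0.
\end{equation}
Indeed, if $K|s|^{1/4}\le k_0$, then $\re\lambda\le|s|^{1/2}\Sigma(K|s|^{1/4})$ and the monotonicity properties apply. Otherwise $\re\lambda\le|s|^{1/2}\le(K/k_0)^{3/2}|s|^{7/8}$.

For $\xi$ near $\xi_*$, denote the unstable eigenvalue by $\lambda(\xi)$ and its eigenfunction, normalized as in \eqref{nondeg}, by $\varphi(\xi)$. The spectral projection on $\{f_2=0\}$ is $\Pi f=\langle f,\varphi\rangle\varphi/\langle\varphi,\varphi\rangle$. Let $L^2_1$ be the space with norm $\norm{(1+y)f}_{L^2}$.

\begin{lemma}\label{resolv}
For each $\eta\in(0,\gamma)$ there is $M\ge1$ such that, with
\begin{equation}\label{rate}
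r(\xi)=\gamma+\frac\eta2+\frac{7\gamma}8(|\xi_1|-1)_++M|\xi_2+K\xi_1|,
\end{equation}
the operator $(\lambda-A(\xi))^{-1}$ is bounded on $L^2_1$, uniformly for $\xi\in\R^2$ and $\re\lambda\ge r(\xi)$.

Moreover, on $\{f_2=0\}$, the operator $(\lambda-A(\xi))^{-1}(1-\Pi)$ is bounded on $L^2_1$, uniformly for $\xi$ near $\xi_*$ and $\re\lambda\ge\gamma/2$.
\end{lemma}

\begin{proof}
We begin with the bound on $L^2$. It suffices to prove an a priori estimate, since the resolvent exists for large $\lambda$ and can then be continued. We have $r\ge c\langle\xi\rangle$ with $c$ independent of $M\ge1$. Testing with $(\mu f',f_3)$, for a large constant $\mu$, gives the estimate for $|\xi|\ge R_0$, with $R_0$ independent of $M$.

Suppose that for $|\xi|\le R_0$ no $M$ works. We obtain $M_n\to\infty$, $\xi^n\to\xi$, $\re\lambda_n\ge r(\xi^n)$ and unit vectors $f_n$ with $(\lambda_n-A(\xi^n))f_n\to0$. As $\re\lambda_n$ is bounded, $\xi$ lies on the line $\R\xi_*$. If $\xi=0$, the real parts of the second, third and first equations show successively that all components of $f_n$ tend to zero, which is absurd. If $\xi\ne0$, Lemma \ref{compact} gives an eigenvalue contradicting \eqref{line}, because $s^{7/8}\le1+\frac78(s-1)$.

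The energy identity now bounds $\partial_y(\lambda-A)^{-1}$ as well. Conjugation by $\langle\mu_1y\rangle/\langle\mu_2y\rangle$, with $0<\mu_2<\mu_1$, preserves \eqref{bc} and changes $A$ by $O(\mu_1)\partial_y+O(\mu_1^2)$. Fixing $\mu_1$ small and letting $\mu_2\to0$ gives the bound on $L_1^2$.

In the same way, Lemmas \ref{compact} and \ref{mode} bound the resolvent for $\xi$ near $\xi_*$, $\re\lambda\ge\gamma/2$ and $|\lambda-\lambda(\xi)|\ge\gamma/4$. The operator $(\lambda-A)^{-1}(1-\Pi)$ is holomorphic in the remaining disc, so the maximum principle completes the proof.
\end{proof}

We record three elementary properties of the rate \eqref{rate}:
\begin{equation}\label{subadd}
r(\xi+\xi')\le r(\xi)+r(\xi')-\frac\gamma8,\qquad r\ge\gamma,\qquad r\ge\frac{7\gamma}8|\xi_1|.
\end{equation}

\section{Estimates on the linearized system}\label{sec4}

\subsection{Scaling and norms}
Fix $n$ and a solution as in Proposition \ref{step}. Put $N=4n+5$ and $\eta=\gamma/(200N)$, and let $r$ be given by Lemma \ref{resolv}. \emph{Constants denoted by $C_N$ depend only on $N$.} Constants denoted by $C$ or $c$ may also depend on the given solution and on the exponents of the weights below, but not on the small parameter $\delta$. The symbol $o(1)$ refers to $\delta\to0$.

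After an orthogonal change of $x$, we have $e=(1,0)$ and $\partial_yu(T,0,0)=(0,\beta_2)$ with $\beta_2>0$. Put $\beta_1=\phi''(0)$ and $J_0=J(T,0,0)$. We pass to new variables by the substitutions
\begin{equation}\label{scale}
\begin{gathered}
t\to T+\frac{\delta^2}{J_0^2}t,\qquad x_1\to\frac{\beta_1\delta^4}{J_0^2}x_1,\qquad x_2\to\frac{\beta_2\delta^3}{J_0^2}x_2,\qquad y\to\delta y,\\
u_1=\beta_1\delta^2\bar u_1,\qquad u_2=\beta_2\delta\,\bar u_2,\qquad J=J_0\bar J.
\end{gathered}
\end{equation}
System \eqref{local} keeps its form, except for the pressure term. Adding $-\beta_1^2\delta^4q$ to the original pressure adds
\[
P_q=\big(\partial_1q,\ \beta_1^2\beta_2^{-2}\delta^2\partial_2q,\ 0\big)
\]
to the right side of the scaled system. Therefore $(\bar u,\bar J)+f$ is a solution if and only if
\begin{equation}\label{pert}
\cL f=P_q+\cN(f),
\end{equation}
where
\begin{align*}
\cL f&=(\partial_t+\bar u\cdot\nabla-\bar J^2\partial_y^2)f+f'\cdot\nabla(\bar u,\bar J)-2\bar Jf_3\,\partial_y^2(\bar u,\bar J)-(0,0,\bar J\dv f'+f_3\dv\bar u),\\
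\cN(f)&=-f'\cdot\nabla f+(2\bar Jf_3+f_3^2)\partial_y^2f+f_3^2\,\partial_y^2(\bar u,\bar J)+(0,0,f_3\dv f').
\end{align*}
We work on $I=[-t_\delta,0]$ and use the notation
\begin{gather*}
t_\delta=2N\gamma^{-1}\log(1/\delta),\qquad R_\delta=\log^2\delta,\qquad\ell=\delta^{-1/4},\\
\rho(y)=\min(1+y,\delta^{-1}),\qquad\omega(x)=1+\delta^5x_1^2+\delta^3x_2^2.
\end{gather*}
All solutions satisfy \eqref{bc} and vanish at $t=-t_\delta$.

For a coefficient $a(t,x,y)$, we write $a=O(B)$ if $|a(t,\cdot,y)|_{R_\delta}\le CB$ for $t\in I$, and we put $a^0(y)=a(0,0,y)$. By regularity,
\[
\bar u_1=O(\delta^{-2}),\qquad\bar u_2=O(\delta^{-1}),\qquad\bar J=O(1),
\]
and each derivative $\partial_y,\partial_t,\partial_2,\partial_1$ gains a factor $\delta,\delta^2,\delta^3,\delta^4$ respectively.

The Fourier transform of $(1+|x|^2)^{-1}$ is positive. It decays exponentially and is integrable together with its gradient. It follows that $|\omega^{-1}|_{R_\delta}=1+o(1)$, that $x_1/\omega=O(\delta^{-5/2})$ and that $x_2/\omega=O(\delta^{-3/2})$. Taylor's formula in $(t,x)$ and $\bar u|_{y=0}=0$ give
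\begin{equation}\label{freeze}
\begin{gathered}
\omega^{-1}(\bar J-\bar J^0),\ \ \omega^{-1}\partial_y^2(\bar u_1-\bar u_1^0)=O(\delta^{3/2}),\qquad\omega^{-1}\partial_y(\bar u-\bar u^0)=O(\delta^{1/2}),\\
\bar u-\bar u^0=t\,O(\delta\rho)+x_1O(\delta^3\rho)+x_2O(\delta^2\rho)=\omega\,O(\delta^{1/2}\rho).
\end{gathered}
\end{equation}
The frozen profiles satisfy $|\partial_y\bar u^0|\le C\rho$ and
\begin{equation}\label{taylor}
\bar u^0=\big(\tfrac12y^2+O(\delta y^3),\ y+O(\delta y^2)\big),\qquad\bar J^0=1+O(\delta y),
\end{equation}
with the corresponding expansions of their derivatives. Assumption \ref{ass} gives
\begin{equation}\label{geom}
\begin{gathered}
\bar u_1^0\ge c\rho^2\ \ (y\ge1),\qquad\partial_y\bar u_1^0\ge c\rho\ \ \big(1\le y\le(y_*+1)/\delta\big),\\
(\bar J^0)^2|\partial_y^2\bar u_1^0|\le\gamma^2/4\ \ (y\ge y_*/\delta).
\end{gathered}
\end{equation}

Next we introduce the norms. Let $\Lambda=\langle D_x\rangle$, and put
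\[
E=\Lambda^2e^{(1+|t|)r(D_x)},\qquad|f|_{(t)}=\norm{Ef}_{L^2(\R^2)}.
\]
By \eqref{subadd} and the algebra property of $H^2(\R^2)$,
\begin{equation}\label{alg}
|fg|_{(t)}\le C_Ne^{-\gamma|t|/8}|f|_{(t)}|g|_{(t)}.
\end{equation}
The logarithm of the symbol of $E$ has Lipschitz constant at most $R_\delta$. Young's inequality therefore gives
\begin{equation}\label{mult}
|af|_{(t)}\le|a|_{R_\delta}|f|_{(t)},\qquad\norm{[E,a]f}_{L^2}\le R_\delta|\nabla a|_{R_\delta}|f|_{(t)}.
\end{equation}
Likewise, the commutators of $a$ with $\Lambda^{1/2}$ and $\partial_1\Lambda^{-1}$ are bounded on $L^2$ by $C|\nabla a|_0$.

The pressure does not decay in $y$, so we localize with the weights $\psi=e^{-\delta|y-y_0|}$, $y_0\ge0$. From now on $\norm\cdot$ is the norm of $L^2(I\times\R^2\times\R_+)$. Set
\begin{align*}
[F]_0&=\norm{\psi\rho F},\\
[F]_1&=\norm{\psi\rho\Lambda^{1/2}F}_{L^\infty_tL^2}+\norm{\psi\rho\Lambda F}+\norm{\psi\rho\Lambda^{1/2}\partial_yF},\\
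[F]_2&=\norm{\psi\rho^{1/2}\partial_yF}_{L^\infty_tL^2}+\norm{\psi\rho^{1/2}\partial_y^2F},
\end{align*}
and
\[
\norm S_\Y=\sup_{y_0}[ES]_0,\qquad\norm f_\X=\sup_{y_0}\big([Ef]_1+[Ef]_2\big).
\]
The norms $\Y_0$ and $\X_0$ are obtained by taking $\psi=1$ and $\rho=1+y$. They dominate the norms $\Y$ and $\X$. On functions supported in $y\le2\ell$, they are at most twice as large.

\subsection{Energy estimates}
Let $(j,b)$ be either $(\bar J,\partial_y^2\bar u_1)$ or $(\bar J^0,\partial_y^2\bar u_1^0)$, and consider
\begin{equation}\label{conj}
\big(\partial_t+r(D_x)+\bar u\cdot\nabla-j^2\partial_y^2\big)F-(2jbF_3,\,0,\,j\dv F')=G.
\end{equation}
We claim that, for each $\psi$,
\begin{align}
[F]_1&\le C\big([G]_0+[F]_0\big),\label{E1}\\
[F]_2^2&\le C\big([G]_0^2+[F]_1^2+[F]_1\norm{\psi\,\partial_y\bar u\cdot\nabla F}\big).\label{E2}
\end{align}
For \eqref{E1}, test with $\psi^2\rho^2\Lambda(\mu F',F_3)$, where $\mu$ is a large constant. The terms $r(D_x)$ and $-j^2\partial_y^2$ control the two integrated norms in $[F]_1$, and the choice of $\mu$ absorbs $j\dv F'$. The transport term and the commutators are small, since $\nabla\bar u$ and $\nabla j$ are $O(\delta)$. The remaining terms are at most $C[F]_1[\Lambda^{1/2}F]_0\le C[F]_1^{3/2}[F]_0^{1/2}$.

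For \eqref{E2}, test with $-\partial_y(\psi^2\rho\,\partial_yF)$ and integrate by parts in the first three terms. The term $r(D_x)$ has a good sign, and the transport term produces the last term of \eqref{E2}. In both computations the boundary terms vanish, by \eqref{bc} and $\bar u|_{y=0}=0$.

\begin{lemma}\label{modelest}
We have $\norm{\cL_0^{-1}S}_{\X_0}\le C_N\norm S_{\Y_0}$.
\end{lemma}

\begin{proof}
For $F=E\cL_0^{-1}S$, we have $(\partial_t+r(\xi)-A(\xi))\hat F=\widehat{ES}$. Lemma \ref{resolv} and Plancherel's theorem for the Laplace transform give $\norm{(1+y)F}\le C_N\norm S_{\Y_0}$. Now use \eqref{E1} and \eqref{E2} with $\bar u=(y^2/2,y)$, $j=b=\psi=1$ and $\rho=1+y$. Here $|\partial_y\bar u|\le\rho$, and all constants depend only on $N$.
\end{proof}

\begin{lemma}\label{crude}
There is $C_0$, independent of $k$ and $\delta$, with the following property. For each integer $k\ge0$, all small $\delta$ and $\omega^kS\in\Y$, the problem $\cL f=S$ has a unique solution in $\X$, and
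\[
\norm{\omega^kf}_\X\le\delta^{-C_0}\norm{\omega^kS}_\Y.
\]
\end{lemma}

\begin{proof}
The function $F=E\omega^kf$ solves \eqref{conj} with $j=\bar J$ and $G=E\omega^kS+\mathcal R$. The error $\mathcal R$ consists of zeroth order terms with coefficients $O(\delta)$, the commutators with $\omega^k$, and the commutators with $E$. Since $\omega^{-1}\bar u\cdot\nabla\omega=O(\delta^{1/2})$ and $\nabla\bar J=O(\delta^3)$, \eqref{mult} gives
\begin{equation}\label{rem}
[\mathcal R]_0\le C\delta^{1/2}[F]_1+\delta^2[F]_2.
\end{equation}
As $|\partial_y\bar u|\le C/\delta$, estimate \eqref{E2} gives $[F]_2\le C([G]_0+\delta^{-1/2}[F]_1)$. So $\mathcal R$ can be absorbed. Multiplying $F$ by $e^{-C_1(t+t_\delta)}$ adds $C_1$ to $r$. For a large $C_1$ independent of $k$, this absorbs the term $[F]_0$ in \eqref{E1}. The total loss is $C\delta^{-1/2}e^{C_1t_\delta}$, a fixed power of $\delta$.

For fixed $\delta$ all coefficients are bounded, and the estimate holds uniformly along the segment joining $\omega^k\cL\omega^{-k}$ to $\partial_t-\partial_y^2$. Existence follows by the method of continuity in the space $\{f\in\X:\partial_tf\in\Y\}$.
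\end{proof}

\subsection{Comparison with the model operator}
Fix an integer $m\ge3$ with $m-2\ge32C_0$. Let $\chi=\chi_0(y/\ell)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}\label{compare}
For small $\delta$, the solution of $\cL f=S$ satisfies
\[
\norm{\omega^mf-\cL_0^{-1}(\chi\omega^mS)}_\X\le C\norm{(1-\chi)\omega^mS}_\Y+C\delta^{1/32}\norm{\omega^{2m-1}S}_\Y.
\]
\end{proposition}

\begin{proof}
Put $F=E\omega^mf$ and $B=\norm{\omega^{m+1}f}_\X+\norm{\omega^mS}_\Y$. By \eqref{rem}, \eqref{freeze} and \eqref{mult}, the function $F$ solves \eqref{conj} with the \emph{frozen} coefficients $j=\bar J^0$, $b=\partial_y^2\bar u_1^0$ and
\begin{equation}\label{frozen}
[G-E\omega^mS]_0\le C\delta^{1/2}B.
\end{equation}
For the second order term we used $\rho^{1/2}\le\delta^{-1/2}$. The same estimates give
\begin{equation}\label{shear}
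\norm{\psi\,\partial_y(\bar u-\bar u^0)\cdot\nabla F}\le C\delta^{1/2}B.
\end{equation}

\medskip\noindent\underline{\it The region $y\le2\ell$.}
By \eqref{freeze} and \eqref{taylor}, replacing the coefficients by those of $\cL_0$ costs $C(\delta\ell^3+\delta^{1/2}\ell)B$. Commuting with $\chi$ costs $C\ell^{-1}B$. Hence Lemma \ref{modelest} yields
\begin{equation}\label{inner}
\norm{\chi\omega^mf-\cL_0^{-1}(\chi\omega^mS)}_\X\le C\delta^{1/4}B.
\end{equation}

\medskip\noindent\underline{\it Smallness of $\partial_1F$ in the sheared region.}
Let $\theta(y)$ be a cutoff supported in $[\ell/2,(y_*+1)/\delta]$ and equal to $1$ on $[\ell,(y_*+\frac12)/\delta]$, with $|\theta'|\le C/\ell$. Put
\[
\Gamma=\partial_1\Lambda^{-1},\qquad\mathcal T=\partial_t+\bar u\cdot\nabla,\qquad H=\mathcal TF.
\]
The equation gives $\norm{\psi\rho^{1/2}H}\le CB$. We differentiate
\[
\mathcal I(t)=\int\psi^2\theta\rho\;\partial_yF\cdot\Gamma F\,dxdy
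\]
in time, using
\[
\mathcal T\partial_yF=\partial_yH-\partial_y\bar u\cdot\nabla F,\qquad\mathcal T\Gamma F=\Gamma H+[\bar u,\Gamma]\cdot\nabla F,
\]
and we integrate by parts in the term containing $\partial_yH$. The terms containing $H$ are then bounded by
\[
C\norm{\psi\rho^{1/2}H}\,\big\Vert\psi\rho^{1/2}\mathbf 1_{y\ge\ell/2}(|F|+|\partial_yF|)\big\Vert\le C\ell^{-1/2}B^2.
\]
The value $\mathcal I(0)$ obeys the same bound, and the terms containing $\nabla\bar u$ are at most $C\delta B^2$. Thus
\[
\int_I\int\psi^2\theta\rho\,(\partial_y\bar u\cdot\nabla F)\cdot\Gamma F\le C\ell^{-1/2}B^2.
\]
By \eqref{shear}, we may replace $\partial_y\bar u$ by $\partial_y\bar u^0$ here. The bounded component $\partial_y\bar u_2^0$ contributes at most $C\ell^{-1}B^2$. For the first component we use \eqref{geom}, and obtain
\begin{equation}\label{hypo}
[\theta^{1/2}\Lambda^{-1/2}\partial_1F]_0\le C\ell^{-1/4}B=C\delta^{1/16}B.
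\end{equation}

\medskip\noindent\underline{\it The region $y\ge\ell$.}
Write $1-\chi=\zeta_1+\zeta_2$, where $\zeta_1$ and $\zeta_2$ are $1-\chi$ times cutoffs which vary on the scale $1/\delta$. We require $\zeta_1$ to be supported in $y\le(y_*+\frac12)/\delta$, and $\zeta_2$ in $y\ge y_*/\delta$. Let $\zeta$ be either of them, and put
\[
W=\zeta F,\qquad Q=\norm{(1-\chi)\omega^mS}_\Y+\delta^{1/16}B.
\]
Test the three equations for $W$ with $\psi^2\rho^2W_1$, $\psi^2\rho^2W_2$ and $\psi^2\rho^2j^{-2}W_3$. On the support of $\zeta$, the derivative of $\zeta$ and the logarithmic derivatives of $\psi$, $\rho$, $j$ are all $O(\ell^{-1})$. Using \eqref{frozen} and $r\ge\gamma$, we find
\begin{align*}
[r^{1/2}W_2]_0&\le CQ,\\
[r^{1/2}W_3/j]_0&\le[r^{-1/2}\partial_1W_1]_0+CQ,\\
[r^{1/2}W_1]_0&\le2\gamma^{-1}\sup_{\operatorname{supp}\zeta}(j^2|b|)\,[r^{1/2}W_3/j]_0+CQ.
\end{align*}
For $\zeta=\zeta_1$, the right side of the second line is at most $CQ$ by \eqref{hypo}. For $\zeta=\zeta_2$, \eqref{subadd} bounds it by $\frac8{7\gamma}[r^{1/2}W_1]_0+CQ$. By \eqref{geom}, the factor in the third line is then at most $\gamma/2$, and the product of the two factors is $4/7<1$. In both cases $[W]_0\le CQ$. Applying \eqref{E1}, \eqref{E2} and \eqref{shear} to $(1-\chi)F$ gives
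\begin{equation}\label{outer}
\norm{(1-\chi)\omega^mf}_\X\le CQ.
\end{equation}

\medskip\noindent\underline{\it Upper bound for $B$.}
Estimates \eqref{inner} and \eqref{outer} with Lemma \ref{modelest} give
\[
\norm{\omega^mf}_\X\le C\norm{\omega^mS}_\Y+C\delta^{1/16}B.
\]
Let $\mu=\delta^{-1/32}$ and $\sigma=\mu/(\mu+\omega)=O(1)$. The identity
\[
\omega=\mu\sum_{i=1}^{m-2}(1-\sigma)^i+\mu^{2-m}\sigma^{m-2}\omega^{m-1}
\]
and Lemma \ref{crude} imply
\[
\norm{\omega^{m+1}f}_\X\le C\delta^{-1/32}\norm{\omega^mf}_\X+C\norm{\omega^{2m-1}S}_\Y.
\]
Hence $B\le C\delta^{-1/32}\norm{\omega^{2m-1}S}_\Y$. Insert this into \eqref{inner} and \eqref{outer}, and add the two estimates.
\end{proof}

\section{Proof of the amplification}\label{sec5}

Put $\kappa=\gamma/16$ and $\norm f_*=\norm{e^{-\kappa|t|}\omega^mf}_\X$. The one-dimensional Sobolev inequality on unit intervals gives
\begin{equation}\label{sup}
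\rho(y)^{3/4}\,|\omega^mf(t,\cdot,y)|_{(t)}\le C_Ne^{\kappa|t|}\norm f_*.
\end{equation}

\subsection{The linear wave}
Choose a small ball around $\xi_*$, depending only on $N$, on which $|r(\xi)-\re\lambda(\xi)|\le\eta$ and the last assertion of Lemma \ref{resolv} holds. Let $a$ be smooth and supported in this ball, with $\int a=1/2$. Choose $\vartheta\in C_0^\infty(0,1)$ such that $\Theta(\xi)=\int\vartheta(s)e^{-\lambda(\xi)s}ds$ does not vanish on the ball. In view of \eqref{nondeg}, we can define
\[
\hat q(t,\xi)=\vartheta(t+t_\delta)\,e^{-\lambda(\xi)t_\delta}\,\frac{a(\xi)\langle\varphi,\varphi\rangle}{i\xi_1\Theta(\xi)\langle(1,0,0),\varphi\rangle},\qquad q=2\re\int e^{ix\cdot\xi}\hat q\,d\xi.
\]
Since $\re\lambda(\xi)\ge\gamma/2$, each derivative of $q$ in the scaled variables is bounded by $C\delta^N$.

\begin{lemma}\label{wave}
There is a solution of $\cL f^L=P_q$ such that, for small $\delta$,
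\[
\norm{f^L}_*\le C_N,\qquad\norm{f_2^L}_*=o(1),\qquad f_3^L(0,0,0)=1+o(1).
\]
\end{lemma}

\begin{proof}
We first remove the response to the pressure far from the wall. Let $\zeta(y)$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By \eqref{taylor}, \eqref{geom} and $K\le1/4$, we have $\xi\cdot\bar u^0\ge c\rho^2$ for $y\ge1$ and $\xi$ near $\xi_*$. Define real functions $g$ and $g_0$, as we defined $q$, through
\[
\hat g=\Big(\frac{\zeta\,\xi_1\hat q}{\xi\cdot\bar u^0},0,0\Big),\qquad\hat g_0=\Big(\frac{\zeta\,\xi_1\hat q}{V},0,0\Big),
\]
and put
\[
S=P_q-\cL g,\qquad S_0=(\partial_1q,0,0)-\cL_0g_0.
\]
The term $\bar u^0\cdot\nabla g_1$ cancels $\zeta\partial_1q$. The symbol of $g$ and its first two $y$-derivatives are bounded by $C\rho^{-2}$ times the size of $\hat q$. The weight $E$ turns that size into at most $Ce^{\eta t_\delta}=C\delta^{-1/100}$. Multiplication by a polynomial in $x$ acts by differentiation in $\xi$, and costs only a power of $t_\delta$. Using the second line of \eqref{freeze} for the remaining transport term, we get
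\[
\rho\,|\omega^{2m-1}S|_{(t)}\le C\delta^{-1/100}t_\delta^C\,(\rho^{-1}+\delta).
\]
The same bound holds for $(1+y)|S_0|_{(t)}$, with $(1+y)^{-1}$ as the last factor. For $y\le2\ell$, \eqref{taylor} shows that it holds for $\rho|\omega^mS-S_0|_{(t)}$, with $\delta$ as the last factor. All these functions vanish for $t\ge1-t_\delta$. Integrating in $y$ and $t$ gives
\begin{gather*}
\norm{\omega^{2m-1}S}_\Y\le C\delta^{-1/100}t_\delta^C,\\
\norm{(1-\chi)\omega^mS}_\Y+\norm{\chi\omega^mS-S_0}_{\Y_0}\le C\ell^{-1/2}\delta^{-1/100}t_\delta^C.
\end{gather*}
Set $f^L=g+\cL^{-1}S$ and $h=\cL_0^{-1}S_0$. Proposition \ref{compare} and Lemma \ref{modelest} give
\[
\norm{\omega^m\cL^{-1}S-h}_\X=o(1).
\]
Also $\norm g_*\le Ce^{(\eta-\kappa)t_\delta}t_\delta^C=o(1)$, because $\eta<\kappa/2$.

It remains to study $h$, whose second component is zero. By Lemma \ref{resolv}, the proof of Lemma \ref{modelest} applies to $(1-\Pi)h$ with $r-\kappa$ in place of $r$. Therefore
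\[
\norm{e^{-\kappa|t|}(1-\Pi)h}_{\X_0}\le C\norm{e^{-\kappa|t|}S_0}_{\Y_0}=o(1).
\]
Write $\Pi\hat h=c(t,\xi)\varphi$. Then $\partial_tc=\lambda(\xi)c+\langle\hat S_0,\varphi\rangle/\langle\varphi,\varphi\rangle$, so $|c|\le C_Ne^{t\re\lambda(\xi)}$. The function $g_0$ has compact support in time, so $\int e^{-\lambda(\xi)t}\langle\widehat{\cL_0g_0},\varphi\rangle dt=0$. By the choice of $\hat q$, it follows that
\[
c(t,\xi)=e^{\lambda(\xi)t}a(\xi)\qquad\text{for }t\ge1-t_\delta.
\]
Since $r-\kappa\le\re\lambda(\xi)-\kappa/2$ on the support of $a$, we get $\norm{e^{-\kappa|t|}\Pi h}_{\X_0}\le C_N$. Finally, the third component of $\Pi h$ at $(0,0,0)$ equals $2\int a=1$.
\end{proof}

\subsection{The nonlinear problem}
Let $\norm f_*\le1$. In each term of $\cN(f)$ we estimate undifferentiated factors by \eqref{sup}, and one factor in $L^2_{t,y}$. Each of two factors absorbs a weight $\omega^m$. The gain $e^{-\gamma|t|/8}=e^{-2\kappa|t|}$ in \eqref{alg} compensates the time weights.

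The worst term for the weight in $y$ is $f_3\partial_y^2f$. We write
\[
\rho f_3\partial_y^2f=\rho^{-1/4}(\rho^{3/4}f_3)(\rho^{1/2}\partial_y^2f),
\]
so a factor $\rho^{-1/4}$ is left over. For $y\le2\ell$, by \eqref{freeze} and \eqref{taylor}, the coefficients $\omega^{-1}\bar J$ and $\omega^{-1}\partial_y^2(\bar u,\bar J)$ have $|\cdot|_{R_\delta}$-norms bounded by an absolute constant. So do the negative powers of $\omega$ that occur, once $\delta$ is small. Consequently
\[
\norm{\chi\omega^{2m-1}\cN(f)}_\Y\le C_N\norm f_*^2,\qquad\norm{(1-\chi)\omega^{2m-1}\cN(f)}_\Y\le C\ell^{-1/4}\norm f_*^2.
\]
Proposition \ref{compare} and Lemma \ref{modelest} now give
\[
\norm{\cL^{-1}\cN(f)}_*\le(C_N+o(1))\norm f_*^2,
\]
and the corresponding Lipschitz estimate for differences.

Thus, if $\eps>0$ is small \emph{depending only on $N$}, the map $f\mapsto\eps f^L+\cL^{-1}\cN(f)$ is a contraction on a ball of radius $C_N\eps$, for all small $\delta$. Its fixed point solves \eqref{pert} with $\eps q$ in place of $q$, and
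\begin{equation}\label{sol}
\norm f_*\le C_N\eps,\qquad\norm{f-\eps f^L}_*\le C_N\eps^2.
\end{equation}
We extend $f$ by zero to $t<-t_\delta$. Undoing the scaling in $(\bar u,\bar J)+f$ defines $(\tilde u,\tilde J)$, and we put $\tilde p=p-\eps\beta_1^2\delta^4q$.

\subsection{Pointwise bounds and regularity}
From \eqref{sup} and \eqref{sol} we obtain, for every $k$,
\begin{equation}\label{point}
|\nabla^kf|\le C_{N,k}\,\eps\,\rho^{-3/4}\omega^{-m}.
\end{equation}
Where $y\le\ell$ and $\omega\le\delta^{-1}$, we have $\bar J=1+o(1)$. Elsewhere $f_3=o(1)$. Hence $\inf\tilde J>0$ if $C_N\eps\le1/4$.

\begin{lemma}\label{schauder}
The solution $(\tilde u,\tilde J,\tilde p)$ is regular. For $t\in I$ and $k\le2$,
\[
|\partial_y^kf(t,0,y)|\le C_N\eps\ \ \text{if }y\le\ell,\qquad|\partial_y^kf(t,0,y)|\le C\rho^{k/3-3/4}\ \ \text{if }y\ge\ell.
\]
\end{lemma}

\begin{proof}
Write \eqref{pert} as
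\[
\partial_tf-(\bar J+f_3)^2\partial_y^2f=-(\bar u+f')\cdot\nabla f+\eps P_q+\cdots,
\]
where the dots are linear in $(f,\nabla f)$ with bounded coefficients. For each $x$, these are uniformly parabolic scalar equations in $(t,y)$, with Dirichlet or Neumann conditions.

Fix $(t_0,y_0)$ and put $d=\rho(y_0)^{-1/3}$. Let $X$ solve $\dot X=\bar u(t,X,y_0)$ with $X(t_0)=0$. Consider
\[
f\big(t_0+d^2s,\ X(t_0+d^2s)+x,\ y_0+dy'\big),\qquad-1\le s\le0,\quad|x|\le1,\quad|y'|\le1,
\]
restricted to the half-space. In the original variables, $X$ stays within $C\delta^2$ of the origin, so $|\partial_y\bar u|\le C\rho$ on this set. The new drift $d^2(\bar u-\dot X)$ is therefore bounded and Lipschitz, since $d^3\rho(y_0)=1$. By \eqref{point}, the new right side is at most $C\eps\rho(y_0)^{-3/4}$.

We apply the Krylov--Safonov and Schauder estimates, in the interior and at a flat boundary \cite[Chapters IV and VII]{Lieb}. The former give a H\"older bound in $(s,y')$, uniformly in $x$. Interpolation with \eqref{point} extends it to $\nabla f$, with a smaller exponent. Then the coefficients and the right side are H\"older continuous, and the Schauder estimates bound two derivatives in $y'$ by $C\eps\rho(y_0)^{-3/4}$. This gives the stated inequalities. For $y_0\le\ell$, the coefficients are close to those of the model by \eqref{freeze} and \eqref{taylor}, so the constant depends only on $N$.

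Repeating the interpolation and the Schauder estimates on unit cylinders shows that all derivatives of $f$ are bounded, with constants depending on $\delta$. Interpolating with the decay in \eqref{point}, each $\partial_t^i\partial_y^kf$ is bounded in $L^2_x$, uniformly in $(t,y)$. On the other hand, by \eqref{sup}, the part of $f$ with frequencies $|\xi|\ge R$ has $L^2_x$ norm at most $Ce^{-cR}$. Interpolation in $(t,y)$ gives the bound $Ce^{-cR/2}$ for the same part of $\partial_t^i\partial_y^kf$. Hence the solution is regular.
\end{proof}

\subsection{End of the proof of Proposition \ref{step}}
Take $T_1=T-\delta^2t_\delta/J_0^2$, which tends to $T$ as $\delta\to0$.

\medskip\noindent\underline{\it Proof of \eqref{stepa}.}
Each derivative in the original variables costs at most $C\delta^{-4}$. Hence $\norm{\tilde p-p}_{C^{n+1}}\le C\delta^{N-4n}$. By \eqref{scale} and \eqref{point}, we have $|\tilde u-u|\le C\delta$. In the original variable $y$, the difference $\tilde J^{-1}-J^{-1}$ is bounded, and it is $o(1)$ for $y\ge\delta\ell$. So $|\tilde Z-Z|=o(1)(1+y)$.

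\medskip\noindent\underline{\it Proof of \eqref{stepb}.}
By \eqref{scale} and Lemma \ref{schauder}, uniformly on $[T_1,T]$,
\[
\frac{\tilde\tau}{\tau(T)}=(1+f_3)(1+\partial_yf_2)\big|_{x=0,\,y=0}+o(1).
\]
This is at least $1/2$ for small $\eps$. At the final time, \eqref{sol} and Lemma \ref{wave} give
\[
|f_3(0,0,0)-\eps|+\sup_y|f_2(0,0,y)|\le C_N\eps^2+o(1).
\]
Interpolating with $|\partial_y^2f_2|\le C_N\eps$ gives $|\partial_yf_2(0,0,0)|\le C_N\eps^{3/2}+o(1)$. We now fix $\eps$, depending only on $N$, small enough for all the conditions in this section. Then $\tilde\tau(T)\ge(1+\eps/2)\tau(T)$ for small $\delta$, and we set $c_n=\eps/2$.

\medskip\noindent\underline{\it Persistence of Assumption \ref{ass}.}
Let $v(y)=(\bar u+f')(0,0,y)$. The new unit vector $\tilde e$ is proportional to $(\beta_2v_2'(0),-\beta_1\delta v_1'(0))$, so $|\tilde e-e|\le C\delta$. In the scaled variable, the derivative of the new profile $\tilde\phi$ is a positive multiple of
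\[
\Psi(y)=v_1'(y)v_2'(0)-v_2'(y)v_1'(0).
\]
We have $\Psi(0)=0$. For $y\le\ell$, Lemma \ref{schauder} and \eqref{taylor} give $|\Psi'-1|\le C_N\eps+o(1)\le1/2$. For $\ell\le y\le(y_*+1)/\delta$, the same lemma and \eqref{geom} give $\Psi\ge c\rho-C>0$. Thus, in the original variable, $\tilde\phi''(0)>0$ and $\tilde\phi'>0$ on $(0,y_*+1]$.

For $y\ge y_*$, Lemma \ref{schauder} gives
\[
\tilde\phi''-\phi''=(\tilde e-e)\cdot\partial_y^2u+\tilde e_1\beta_1\partial_y^2f_1+\tilde e_2\beta_2\delta^{-1}\partial_y^2f_2=o(1)
\]
uniformly, where the derivatives of $f$ are the scaled ones. In the same region $\tilde\phi-\phi$ and $\tilde J-J$ are uniformly $o(1)$. Finally $\tilde p=p$ near $t=T$, so
\[
(\tilde J^2\tilde\phi'')(0)=\tilde e\cdot\nabla p(T,0)=(J^2\phi'')(0)+o(1).
\]
The remaining inequalities of Assumption \ref{ass} are strict, so they persist. This proves Proposition \ref{step}. \qed

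\section{Proof of the main results}\label{sec6}

\begin{theorem}\label{general}
Let $(u^{(0)},J^{(0)},p^{(0)})$ be a regular solution on $[0,T]$ satisfying Assumption \ref{ass}. Let $\eps_1\in(0,T)$ and $n_1\in\mathbb N$. There is a solution $(u,J,p)$ of \eqref{local} on $[0,T)$, regular on every $[0,T']$ with $T'<T$ and equal to the given one for $t\le T-\eps_1$, with the following properties. The difference $p-p^{(0)}$ extends to $[0,T]\times\R^2$ with all derivatives bounded, and
\[
\norm{p-p^{(0)}}_{C^{n_1+1}}+\sup|u-u^{(0)}|+\sup\frac{|Z-Z^{(0)}|}{1+y}\le\eps_1,\qquad\lim_{t\to T}\tau(t)=\infty.
\]
\end{theorem}

\begin{proof}
Choose a non-decreasing sequence $n_i\to\infty$, starting with $n_1$, such that $\sum_ic_{n_i}=\infty$. It suffices to repeat each value $n$ at least $1/c_n$ times.

Apply Proposition \ref{step} successively with $n=n_i$ and with tolerances at most $2^{-i}\eps_1$. Take these tolerances so small that the starting times $T_i$ increase to $T$. The $i$-th solution equals the preceding one on $[0,T_i]$, so the sequence is eventually constant on each $[0,T']$. Call its limit $(u,J,p)$.

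By \eqref{stepa}, the series of pressure increments converges in every $C^n([0,T]\times\R^2)$, and the stated bounds hold. On $[T_i,T_{i+1}]$ the limit is the $i$-th solution. There \eqref{stepb} gives
\[
\tau(t)\ge\frac12\tau^{(0)}(T)\prod_{k<i}(1+c_{n_k}),
\]
and the right side tends to infinity with $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b\ge0$ be a smooth function of time, vanishing near $t=0$ and small in $C^{n_0+1}$, with $b(T)>0$. Put $p^{(0)}=b(t)x_1$, $J^{(0)}=1$ and
\[
u^{(0)}_1=-\int_0^tb(s)\erf\frac y{2\sqrt{t-s}}\,ds,\qquad u_2^{(0)}=\erf\frac y{2\sqrt{1+t}}.
\]
This is a regular solution of \eqref{local}. At time $T$, the ratio
\[
h(y)=-\frac{\partial_yu_1^{(0)}}{\partial_yu_2^{(0)}}=\int_0^Tb(s)\sqrt{\frac{1+T}{T-s}}\,\exp\Big(\frac{y^2}{4(1+T)}-\frac{y^2}{4(T-s)}\Big)ds
\]
is positive and strictly decreasing. Take $e$ to be the unit vector in the direction of $(1,h(0))$. Then $\phi'$ is a positive multiple of $(h(0)-h(y))\partial_yu_2^{(0)}$, so $\phi'>0$ for $y>0$. Also $\phi''(0)=e_1b(T)>0$, and $\phi''\to0$ at infinity. Hence Assumption \ref{ass} holds for large $y_*$.

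Apply Theorem \ref{general} with $n_1=n_0+1$ and a small $\eps_1$. Since $\nabla p$ is smooth and small in $C^{n_0+1}$, the method of characteristics solves \eqref{bern} on $[0,T]$ with $U(0)=(0,1)$. The solution has bounded derivatives of all orders and satisfies the required smallness. The difference $v=u-U$ solves
\[
(\partial_t+u\cdot\nabla-J^2\partial_y^2)v+v\cdot\nabla U=0.
\]
On each $[0,T']$, the maximum principle gives $|v|\le Ce^{Ct-y}$. By interpolation, all derivatives of $v$ decay exponentially as well.

Let $(\mathbf u,w)$ be given by Lemma \ref{conv}. On $[0,T']$, the change of variable $y\mapsto Z$ and its inverse are Lipschitz, and their derivatives grow at most polynomially. So $(\mathbf u,w)$ solves \eqref{prandtl}, and (i) holds. Next,
\[
|\mathbf u(t,x,Z)-\mathbf u^R(t,Z)|\le|u-u^{(0)}|+\int_0^Tb\,ds+|\mathbf u^R(t,y)-\mathbf u^R(t,Z)|.
\]
The last term is at most $C\eps_1$, because $|Z-y|\le\eps_1(1+y)$ and $(1+z)\partial_z\mathbf u^R$ is bounded. This gives (ii) when $b$ and $\eps_1$ are small. Finally $|\partial_z\mathbf u(t,0,0)|=\tau(t)\to\infty$, which is (iii).
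\end{proof}

\end{document}
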